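# The optimal trade-off between quantum queries and classical random samples

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every property of $n$-bit strings that is testable with a constant number $q$ of quantum queries is testable classically from $n^{1-\Omega(1/q^2)}$ uniformly random coordinates, and the order $1/q^2$ is optimal. The simulation applies to every robust quantum query algorithm, even one that receives a long classical proof. It follows that the optimal length of a relaxed locally decodable code with a $q$-query quantum decoder is $k^{1+\Theta(1/q^2)}$. It also follows that, for constant-query proofs of proximity, replacing an $O(\log n)$-qubit proof can require $n/\mathrm{polylog}\,n$ classical bits.

## 1. Introduction

### 1.1 The problem and previous results

How many uniformly random coordinates are needed to replace $q$ well-chosen queries?

**Classical queries.** Goldreich and Ron [GoR] studied this question for property testers. Fischer, Lachish and Vasudev [FLV] gave a sublinear bound for nonadaptive testers. Gur and Lachish [GL] used sampling to prove the first lower bound for relaxed locally decodable codes.

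Dall'Agnol, Gur and Lachish [DGL] obtained $n^{1-1/O(q^2\log^2q)}$ samples for all robust classical algorithms. They asked for the optimal bound and for extensions to other families of local algorithms. Carenini obtained a near-optimal bound for nonadaptive testers (see [GGS2]).

Goldberg, Gur and Saraogi [GGS1, GGS2] proved that classical relaxed decoders require length $k^{1+\Omega(1/q)}$, matching [BGHSV]. Gur and Rothblum [GuR] gave properties with $q$-query, logarithmic-length proofs of proximity that need $n^{1-O(1/q)}$ queries without a proof.

**Quantum queries.** A $q$-query quantum algorithm can be simulated with $O_q(n^{1-1/(2q)})$ classical queries [AA, BGGS]. Those queries are not uniform and depend on the algorithm. They therefore cannot be shared among different properties, proofs or message indices.

To my knowledge, the following were open for general constant $q$:

- whether quantum testers can be replaced by $o(n)$ random samples;
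- whether proofs of proximity with quantum verifiers and logarithmic classical proofs imply sublinear classical testers;
- whether codes with quantum relaxed decoders must have superlinear length.

We answer all three affirmatively, with the optimal dependence on $q$ up to a constant factor in the exponent.

### 1.2 Results

Inputs lie in $\{\pm1\}^n$, and running time is unrestricted. A **$p$-sampler** is a classical algorithm that sees $(R,x_R)$, where $R$ contains each coordinate independently with probability $p$. Its sample complexity is $pn$.

An **$(\ell,q,r)$-verifier** for $X,Y\subseteq\{\pm1\}^n$ is a family of $q$-query quantum algorithms $A_\pi$, indexed by $\pi\in\{0,1\}^\ell$, such that:

- every $x\in X$ is accepted by some $A_\pi$ with probability at least $2/3$;
- every string within Hamming distance $r$ of $Y$ is accepted by every $A_\pi$ with probability at most $1/3$.

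An algorithm without a proof is covered by $\ell=1$.

**Theorem 1.** There are absolute constants $c,C>0$ with the following property. Let $n\ge2$, $\ell,q\ge1$ and $1\le r\le n$. If $(X,Y)$ has an $(\ell,q,r)$-verifier, then a $p$-sampler distinguishes $X$ from $Y$ with error at most $1/n$, where
$$p=\min\left\{1,\ C(\log n)^5(\ell/r)^{c/q^2}\right\}.$$

An *$\varepsilon$-tester* for $\Pi$ accepts members of $\Pi$ and rejects strings at distance greater than $\varepsilon n$ from $\Pi$, each with probability at least $2/3$. In an *$\varepsilon$-proof of proximity*, members must be accepted with some proof and far strings rejected with every proof.

A *relaxed decoder* for $\mathcal C:\{0,1\}^k\to\{\pm1\}^n$ receives an index $i$. On $\mathcal C(s)$ it outputs $s_i$ with probability at least $2/3$. On any word within its decoding radius of $\mathcal C(s)$, it outputs $s_i$ or $\bot$ with probability at least $2/3$.

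**Theorem 2.** Fix $q$, $\varepsilon>0$ and a positive relative decoding radius. The following hold for large lengths, with absolute constants in the exponents.

1. Every property with a $q$-query quantum $\varepsilon$-tester has a classical $2\varepsilon$-tester using $n^{1-\Omega(1/q^2)}$ samples. Some such properties require $n^{1-O(1/q^2)}$ samples.
2. The same upper bound holds for properties with a $q$-query quantum $\varepsilon$-proof of proximity using at most $n^{0.99}$ classical proof bits. Some such properties, with $O(\log n)$ proof bits, require $n^{1-O(1/q^2)}$ queries from every adaptive classical $2\varepsilon$-tester.
3. Every code with a $q$-query quantum relaxed decoder has $n\ge k^{1+\Omega(1/q^2)}$. Some such codes have $n\le k^{1+O(1/q^2)}$.

The examples exist for every sufficiently large $q$ and infinitely many lengths, with $\varepsilon$ and the radius equal to absolute constants.

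Together with [GGS2], part 3 shows that length $k^{1+\alpha}$ takes $\Theta(1/\alpha)$ classical queries but $\Theta(1/\sqrt\alpha)$ quantum queries, as $\alpha\to0$.

Theorem 1 fails for quantum proofs, and this yields a separation.

**Theorem 3.** For an absolute $\varepsilon>0$ and every large $n$, some $\Pi\subseteq\{\pm1\}^n$ has an $\varepsilon$-proof of proximity with $O(\log n)$ proof qubits and $O(1)$ queries. Every $\varepsilon$-proof of proximity for $\Pi$ with $\ell\ge1$ classical proof bits and $q$ quantum queries has
$$\ell\ge n/(\log n)^{O(q^2)}.$$

For constant $q$ this is maximal up to polylogarithmic factors, since the input itself is an $n$-bit proof. The separation in [DGMT] uses unitary oracles and subconstant $\varepsilon$. The classical-oracle separations of QMA from QCMA [BHNZ, BHV] are incomparable with Theorem 3. They allow far more queries but, to my knowledge, give no proof-length bound nearly linear in the oracle length.

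### 1.3 Method

The key idea comes from [GL], building on [FLV]: **guess a kernel of heavily queried coordinates, sample the rest, and use robustness to make wrong guesses harmless.** As in [GGS2], we guess the kernel's location too and require accuracy only for the correct guess. Our kernel threshold is an analogue of the one in [GGS1].

Replacing a quantum query by an unbiased estimate from samples, in the spirit of [AA, BGGS], creates two new difficulties.

First, each replacement amplifies earlier errors. We therefore rebuild the algorithm from its adversary vectors, so that coordinates just outside the kernel are queried only a few times. This adapts the catalyst construction of Belovs, Jeffery and Yolcu [BJY].

Second, noise disturbs interference and can make new coordinates heavy. We learn those coordinates in pilot runs and mask them. The sampler then certifies its own accuracy, with enough confidence for a union bound over all guesses.

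## 2. Tools and parameters

**Fact A (adversary bound and its dual [HLS, Rei]).** There is an absolute $C_0\ge1$ as follows. Suppose a $q$-query quantum algorithm distinguishes $X'$ from $Y'$ with error at most $1/3$. Then there are vectors $v_{z,i}$ in a finite-dimensional real Hilbert space $\mathcal F$, for $z\in X'\cup Y'$, such that $\sum_i\|v_{z,i}\|^2\le C_0q$ and
$$\sum_{i:x_i\ne y_i}\langle v_{x,i},v_{y,i}\rangle=1\qquad(x\in X',\ y\in Y').$$

We use this in the following form. Let $\mathcal H=\bigoplus_{i=1}^n(\mathcal F\oplus\mathcal F)$. Let $P_i$ project onto summand $i$, and put $P_S=\sum_{i\in S}P_i$. Let $Z_i$ act as $I\oplus(-I)$ on summand $i$ and as zero elsewhere.

Form $u_x$ by placing $\sqrt{C_0q}\,v_{x,i}$ in the $x_i$-eigenspace of $Z_i$, for each $i$. Form $w_y$ by placing $v_{y,i}/\sqrt{C_0q}$ in the $(-y_i)$-eigenspace. With $W=C_0^2q^2$, we get
$$\|u_x\|^2\le W,\quad \|w_y\|\le1,\quad \langle u_x,w_y\rangle=1,\quad x_iZ_iu_x=P_iu_x,\quad y_iZ_iw_y=-P_iw_y.\tag{1}$$

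**Fact B (Gaussian polynomials).** Let $F$ be a nonnegative, nonzero polynomial of degree at most $D$ in independent Gaussians. Then
$$\Pr[F\le\lambda^{-D}\,\mathbb EF]=O(D/\lambda),\qquad \|F\|_s\le(e\sqrt s)^D\,\mathbb EF\quad(s\ge2).$$
The first bound is the Carbery–Wright inequality [CW]. The second is hypercontractivity [OD, Chapters 9 and 11].

**Parameters.** Put $L=\lceil\log_2n\rceil$ and $\gamma=2^{-24}$. Let $N=\Theta(q^2)$ be the least power of $4$ with $N\ge W/\gamma$. Set
$$\mathcal D=\{4^4,4^5,\dots,N\},\qquad \Lambda=\left\lfloor(r/\ell)^{1/(400N)}\right\rfloor .$$
Elements of $\mathcal D$ are called *classes*.

Choose $c$ so that $c/q^2\le1/(400N)$ for all $q$. If $n$ is below an absolute constant or $\Lambda<L^5$, Theorem 1 holds with $p=1$ once $C$ is large. So assume that $n$ is large and $\Lambda\ge L^5$. In particular $400N\le L$. It suffices to construct a sampler with $p=L^5/\Lambda$.

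## 3. Kernels and circuits

### 3.1 Choosing the kernel

The next lemma replaces the daisy lemma of [GL].

**Lemma 4.** Let $u\in\mathcal H$ satisfy $\|u\|^2\le W$. There is a partition of $[n]$ into a set $K$ of size $k\in[\ell,r]$ and possibly empty sets $I_d$, $d\in\mathcal D$, such that $u^d=P_{I_d}u$ satisfies
$$\|u^d\|^2\le d,\qquad \|P_Su^d\|\le 1/d\quad\text{whenever }|S|\le k\Lambda^{50d}.$$

*Proof.* Rank the coordinates by decreasing mass $\|P_iu\|^2$. Let $\rho=\Lambda^{400}$, and let $F(j)$ be the total mass of ranks at most $\ell\rho^j$. Choose an integer $\theta\ge0$ maximizing $F(\theta)-\gamma\theta$.

Then $\theta\le W/\gamma\le N$, so $k=\ell\rho^\theta\le r$. By maximality, the ranks in $(k,k\rho^j]$ have total mass at most $\gamma j$ for every integer $j\ge1$.

Let $K$ consist of the first $k$ ranks. Assign the remaining ranks as follows:

- $I_{256}$ receives $(k,k\rho^{256}]$;
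- $I_d$ receives $(k\rho^{d/4},k\rho^d]$ for $256<d<N$;
- $I_N$ receives all ranks above $k\rho^{N/4}$.

In every case $\|u^d\|^2\le\gamma d$. For $d=256$ we have $\gamma d=d^{-2}$, which proves both claims.

For $d>256$, a coordinate of $I_d$ has mass at most the average over the ranks in $(k,k\rho^{d/4}]$. This average is at most $d/(k\Lambda^{100d})$. Hence $\|P_Su^d\|^2\le d\Lambda^{-50d}\le d^{-2}$. ∎

For each $\pi$, apply Fact A to $A_\pi$. Take $X'$ to be the members of $X$ that it accepts with probability at least $2/3$, and $Y'$ to be the radius-$r$ neighbourhood of $Y$.

A **guess** is a triple $\Gamma=(\pi,K,\kappa)$ with $\ell\le|K|\le r$ and $\kappa\in\{\pm1\}^K$. Assign each $x\in X$ a *correct guess*: an accepting $\pi$, the set $K$ that Lemma 4 gives for $u_x$, and $\kappa=x_K$. Let $X_\Gamma$ be the set of inputs assigned $\Gamma$.

Fix a guess and write $k=|K|$. For $y\in Y$, let $y'$ be $y$ overwritten by $\kappa$ on $K$. By robustness, $w_{y'}$ is defined. Put $\bar w_y=w_{y'}-P_Kw_{y'}$.

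Each $x\in X_\Gamma$ agrees with $y'$ on $K$, so $K$ contributes nothing to $\langle u_x,w_{y'}\rangle$. Thus (1) gives
$$\sum_d\langle u_x^d,\bar w_y\rangle=1,\qquad \|\bar w_y\|\le1,\qquad y_iZ_i\bar w_y=-P_i\bar w_y\ \text{ for all }i.\tag{2}$$

### 3.2 A circuit that tolerates masks

In $\mathbb R\oplus\bigoplus_{d\in\mathcal D}\mathcal H$, define
$$\alpha_x=\left(1,(d^{-1/4}u_x^d)_d\right),\qquad \beta_y=\left(1,(-d^{1/4}\bar w_y)_d\right).$$
By (2), $\alpha_x\perp\beta_y$ for $x\in X_\Gamma$ and $y\in Y$. Let $V$ be the reflection that fixes the span of these $\alpha_x$ and negates its orthogonal complement. Then $V\alpha_x=\alpha_x$ and $V\beta_y=-\beta_y$.

The circuit acts on the direct sum
$$\mathbb R^N\oplus\bigoplus_{d\in\mathcal D}\mathcal H^{\oplus N/d}.$$
The summand indexed by $d$ is *register $d$*, and its $N/d$ copies of $\mathcal H$ are *cells*. The initial vector $\mathbf e$ is $N^{-1/2}(1,\dots,1)\in\mathbb R^N$, with all cells zero.

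For $j=0,\dots,N-1$, the circuit does the following.

1. For each $d$ such that $N/d$ divides $j$, it executes a *query slot of class $d$*.
2. It applies $V$ to coordinate $j$ of $\mathbb R^N$ together with cell $j\bmod(N/d)$ of each register $d$.

There are exactly $d$ slots of class $d$. Number all slots $t=1,\dots,T$ in time order, and let $d_t$ be the class of slot $t$. At most $2h$ slots have class at most $h$, and $T\le2N$.

Slot $t$ has a **mask** $M_t\subseteq[n]$, to be chosen later. Given a *table* $a\in\mathbb R^n$, its operator $Q_t(a)$ applies
$$\sum_{i\notin M_t}a_iZ_i-P_{M_t}$$
to every cell of register $d_t$, and is the identity elsewhere. We have $\|Q_t(a)\|\le\max(1,\|a\|_\infty)$, and $Q_t(a)$ is orthogonal when $a\in\{\pm1\}^n$.

Let $U(z)$ be the whole circuit with table $z$ in every slot. Its *value* is $f(z)=\langle\mathbf e,U(z)\mathbf e\rangle$.

**Lemma 5.** For arbitrary masks, $f(y)\le-1/2$ for all $y\in Y$. If $|M_t|\le k\Lambda^{50d_t}$ for all $t$, then $f(x)\ge1/2$ for all $x\in X_\Gamma$.

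*Proof.* For $y\in Y$, let $\xi$ hold $N^{-1/2}d^{1/4}\bar w_y$ in every cell of register $d$, and zero in $\mathbb R^N$. Then $\|\xi\|^2\le\sum_d d^{-1/2}\le1/8$.

Run the circuit on $\mathbf e+\xi$. By (2), a class-$d$ slot negates every cell of register $d$, whatever its mask. The next $N/d$ applications of $V$ visit each of these cells once. Inductively, every application of $V$ acts on $N^{-1/2}\beta_y$. It restores the visited cells and negates one coordinate of $\mathbb R^N$. Hence $U(y)(\mathbf e+\xi)=-\mathbf e+\xi$, and
$$f(y)\le-1+\|\xi\|\le-1/2.$$

For $x\in X_\Gamma$, let $\xi$ instead hold $N^{-1/2}d^{-1/4}u_x^d$ in every cell of register $d$. Again $\|\xi\|^2\le\sum_dd^{-1/2}\le1/8$.

Every application of $V$ fixes $\mathbf e+\xi$. By (1) and Lemma 4, a slot $t$ of class $d$ moves this vector by
$$2d^{-3/4}\|P_{M_t}u_x^d\|\le2d^{-7/4}.$$
All the operators are orthogonal, so $U(x)$ moves it by at most $2\sum_dd^{-3/4}<0.05$. Therefore $f(x)\ge1-0.05-\|\xi\|\ge1/2$. ∎

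## 4. The sampler

### 4.1 Noisy copies and trials

Let $z$ be the input and put $\sigma=\Lambda/L$. A *noisy copy* of $z$ is $z+\sigma g$, where $g$ is a standard Gaussian vector.

A sampler with $p=L^5/\Lambda$ can generate $L^4$ independent noisy copies exactly. Indeed, $\mathcal N(1,\sigma^2)$ and $\mathcal N(-1,\sigma^2)$ have total variation distance at most $1/\sigma$. Their $L^4$-fold products therefore have distance at most $p$, so they can be written as $(1-p)\nu_0+p\nu_{\pm1}$ with a common $\nu_0$. For coordinate $i$, draw from $\nu_{z_i}$ if $i$ was sampled and from $\nu_0$ otherwise.

A **trial** consists of two independent noisy copies $a^{t,0},a^{t,1}$ for each slot $t$. It is **bounded** if all its entries have absolute value at most $\Lambda$. By the Gaussian tail bound, this fails with probability $n^{-\omega(1)}$.

Fix a guess and masks. For $b\in\{0,1\}^{\mathcal D}$ and $h\in\mathcal D$, consider the run from $\mathbf e$ in which slot $s$ uses table $a^{s,b(d_s)}$ if $d_s\le h$, and table $z$ otherwise. Let $\psi_t^{b,h}$ be its vector just before slot $t$. In a bounded trial,
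$$\|\psi_t^{b,h}\|\le\Lambda^{2h}.\tag{3}$$

Let $P_{t,S}$ and $Z_{t,i}$ apply $P_S$ and $Z_i$ to every cell of register $d_t$, and be zero elsewhere. Define a *weight* and its *estimate* by
$$\mu_t^b(S)=\|P_{t,S}\psi_t^{b,d_t}\|^2,\qquad \hat\mu_t^b(S)=\langle\psi_t^{b,N},P_{t,S}\psi_t^{b',N}\rangle,$$
where $b'$ is $b$ with the bits of all classes greater than $d_t$ flipped. Both quantities involve only the masks before slot $t$.

Let $\hat f$ be the circuit's value with tables $a^{t,0}$. The sampler can compute $\hat\mu$ and $\hat f$, because they use only noisy copies.

Put $m_d=k\Lambda^d$. A set is **small** for slot $t$ if its size is at most $m_{d_t}$. Slot $t$ is **light** in a trial if
$$\mu_t^b(S)\le\Lambda^{-30d_t}\quad\text{for all }b\text{ and all small }S\text{ disjoint from }M_t.$$

**Lemma 6.** Fix any input $z$, guess and masks. Except with probability $e^{-k\Lambda}$, a trial is either unbounded or satisfies both statements below.

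(a) For every $t$: if all slots before $t$ are light, then $|\hat\mu_t^b(S)-\mu_t^b(S)|\le\Lambda^{-40d_t}$ for all $b$ and all small $S$.

(b) If all slots are light, then $|\hat f-f(z)|\le1/4$.

*Proof.* **One replacement.** Let slot $s$ have class $h$. Replace $z$ by a noisy copy $a$ in an expression $\langle\phi,Q_s(z)\psi\rangle$, where $(\phi,\psi)$ is independent of $a$. The change is
$$\sum_{i\notin M_s}(a_i-z_i)\langle\phi,Z_{s,i}\psi\rangle,$$
and $|\langle\phi,Z_{s,i}\psi\rangle|\le\|P_{s,\{i\}}\phi\|\,\|P_{s,\{i\}}\psi\|$.

Let $B$ consist of the $m_h$ coordinates outside $M_s$ with largest $\|P_{s,\{i\}}\psi\|$, or all of them if there are fewer. Put $\eta=\|P_{s,B}\psi\|$. In a bounded trial, Cauchy–Schwarz bounds the contribution of $B$ by $2\Lambda\|\phi\|\eta$.

Given $(\phi,\psi)$, the remaining sum is a centred Gaussian of variance at most $\sigma^2\|\phi\|^2\eta^2/m_h$. Its absolute value exceeds $2\Lambda\|\phi\|\eta$ with probability at most $e^{-m_h}$. Call this a *failure*. In a bounded trial without failure, the change has absolute value at most
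$$4\Lambda\|\phi\|\eta.\tag{4}$$

**Part (a).** Write $d=d_t$ and start from
$$\mu_t^b(S)=\langle\psi_t^{b,d},P_{t,S}\psi_t^{b',d}\rangle.$$
Process the classes $h>d$ in increasing order. For each $h$, replace the class-$h$ tables of the left factor in time order, and then those of the right factor. This ends at $\hat\mu_t^b(S)$.

Since $b(h)\ne b'(h)$, each replacement introduces a noisy copy that does not yet occur in the expression. The required independence therefore holds.

For a replacement at slot $s$ of class $h$, the vector $\psi$ is $\psi_s^{b,h}$ or $\psi_s^{b',h}$. Lightness of slot $s$ gives $\eta\le\Lambda^{-15h}$. The vector $\phi$ involves at most $4h$ noisy slots, so $\|\phi\|\le\Lambda^{4h}$.

There are at most $2h$ replacements of class $h$. If none fails, (4) bounds the total error by
$$\sum_{h\in\mathcal D,\ h\ge4d}8h\Lambda^{1-11h}\le\Lambda^{-40d}.$$

**Part (b).** Make the same replacements in the single run defining $f(z)$, processing all classes. If none fails, the error is at most $\sum_{h\in\mathcal D}8h\Lambda^{1-11h}\le1/4$.

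**Union bound.** A class-$h$ replacement in part (a) concerns a set of size at most $m_{h/4}$. There are at most $L$ choices for each of $t$ and $b$. So the total number of class-$h$ replacements in both parts is at most
$$3L^3(n+1)^{m_{h/4}}\le e^{m_h/2}.$$
The probability of any failure is at most $\sum_he^{-m_h/2}\le e^{-k\Lambda}$. ∎

### 4.2 The algorithm

For each guess, do the following.

1. **Learn masks.** For $t=1,\dots,T$, take $L^2$ fresh trials, called *pilots*, and start with $M_t=\emptyset$. While some pilot has a small set $S$ disjoint from $M_t$ with $\hat\mu_t^{0}(S)>2\Lambda^{-40d_t}$, add $S$ to $M_t$. Here $0$ denotes the all-zero $b$.
2. **Evaluate.** Take one more fresh trial. The guess *passes* if this trial is bounded, $\hat f\ge0$, and $\hat\mu_t^b(S)\le\frac12\Lambda^{-30d_t}$ for all $t$, $b$ and small $S$ disjoint from $M_t$.

Accept if some guess passes.

The loop in step 1 terminates because each added set is nonempty. All guesses reuse the same trials, so $2T(TL^2+1)\le L^4$ noisy copies suffice.

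### 4.3 Soundness

Let the input be $y\in Y$. Fix a guess and condition on the pilots. This fixes the masks and leaves the final trial independent.

Suppose the guess passes and the conclusions of Lemma 6 hold. By part (a) and induction on $t$, every slot is light, since
$$\tfrac12\Lambda^{-30d_t}+\Lambda^{-40d_t}\le\Lambda^{-30d_t}.$$
Part (b) and Lemma 5 then give $\hat f\le-1/4$, a contradiction.

Thus a guess with $|K|=k$ passes with probability at most $e^{-k\Lambda}$. There are at most $2^\ell(2n)^k\le(4n)^k$ such guesses. The acceptance probability is at most
$$\sum_{k\ge1}(4ne^{-\Lambda})^k\le1/n.$$

### 4.4 Completeness

Let the input be $x\in X$, and consider its correct guess. "With high probability" means with failure probability $n^{-\omega(1)}$. We use only polynomially many such events.

Given $M_1,\dots,M_{t-1}$, let $\bar\mu_t(S)$ be the expectation of $\mu_t^b(S)$ over a fresh trial. It does not depend on $b$. Write $d=d_t$.

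Each $\mu_t^b(\{i\})$ is a nonnegative Gaussian polynomial of degree at most $4d$. Apply Fact B with $\lambda=\Lambda$, and with $s=L^2$ followed by Markov's inequality. This gives
$$\Pr\left[\mu_t^b(\{i\})<\Lambda^{-4d}\bar\mu_t(\{i\})\right]\le\tfrac12,\tag{5}$$
$$\Pr\left[\mu_t^b(\{i\})>\Lambda^{4d}\bar\mu_t(\{i\})\right]\le2^{-L^2}.\tag{6}$$
Both bounds are trivial if the polynomial is zero.

Call $M_t$ **good** if $|M_t|\le k\Lambda^{50d}$ and $\bar\mu_t(S)\le\Lambda^{-35d}$ for every small $S$ disjoint from $M_t$. If $M_t$ is good, then by (6) a fresh trial satisfies, with high probability,
$$\mu_t^b(S)\le\Lambda^{-31d}\quad\text{for all }b\text{ and all small }S\text{ disjoint from }M_t.\tag{7}$$
In particular, slot $t$ is light in that trial.

We show by induction that all masks are good with high probability. Condition on good masks $M_1,\dots,M_{t-1}$. With high probability, every pilot for slot $t$ is bounded and has all earlier slots light. By Lemma 6(a), with high probability all its estimates for small sets are then accurate to within $\Lambda^{-40d}$.

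*Size of the mask.* Each set added to $M_t$ has true weight greater than $\Lambda^{-40d}$ in some pilot. The added sets are disjoint, and by (3) each pilot has total weight at most $\Lambda^{4d}$. Hence
$$|M_t|\le m_dL^2\Lambda^{44d}\le k\Lambda^{50d}.$$

*Remaining weight.* When the loop stops, every small $S$ disjoint from $M_t$ has true weight at most $3\Lambda^{-40d}$ in every pilot. By (5), except with probability $n2^{-L^2}$, every coordinate $i$ has weight at least $\Lambda^{-4d}\bar\mu_t(\{i\})$ in some pilot. Summing over the pilots gives
$$\bar\mu_t(S)\le\Lambda^{4d}\cdot L^2\cdot3\Lambda^{-40d}\le\Lambda^{-35d}.$$
So $M_t$ is good.

With high probability, the final trial is bounded and satisfies (7) for every slot, as well as the conclusions of Lemma 6. Every tested estimate is then at most
$$\Lambda^{-31d_t}+\Lambda^{-40d_t}\le\tfrac12\Lambda^{-30d_t}.$$
Lemmas 5 and 6(b) give $\hat f\ge1/4$. The correct guess passes, and Theorem 1 follows. ∎

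## 5. Proof of Theorem 2

In this section $k$ denotes the message length.

### 5.1 The general bounds

For parts 1 and 2, apply Theorem 1 with $X=\Pi$, with $Y$ the strings $2\varepsilon$-far from $\Pi$, and with $r=\lfloor\varepsilon n\rfloor$.

For codes we use the information bound underlying [GL, GGS2]. Let $s$ be uniform. If each bit $s_i$ can be predicted with probability at least $2/3$ from a $p$-sample of $\mathcal C(s)$, then Fano's inequality gives
$$pn\ge I\big(s;R,\mathcal C(s)_R\big)\ge(1-H_2(1/3))\,k,\tag{8}$$
where $H_2$ is binary entropy.

Given a relaxed decoder and an index $i$, accept exactly when the decoder outputs $1$. This is a $(1,q,\Omega(n))$-verifier for
$$X=\{\mathcal C(s):s_i=1\},\qquad Y=\{\mathcal C(s):s_i=0\}.$$
Theorem 1 and (8) give $k\le n^{1-\Omega(1/q^2)}$, as required for part 3.

### 5.2 The matching examples

We combine the hierarchical construction of [BGHSV] with amplitude amplification. We use three published results.

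- There are systematic binary codes $E$ of constant rate, with linear-size encoding circuits and relative distance at least $20\delta$, for an absolute $\delta>0$ [Spi].
- Fix $\alpha>0$. Every size-$m$ circuit has a PCP of proximity of length $m\,\mathrm{polylog}\,m$ with $O(1)$ queries to the input and proof. Satisfying inputs with correct proofs are always accepted. Inputs $\alpha$-far from satisfying are rejected with probability at least $1/2$, whatever the proof [BS, Din].
- If an $O(1)$-query randomized check rejects with probability at least $\eta$, then $O(\eta^{-1/2})$ quantum queries find a rejecting run with probability at least $2/3$ [BHMT].

**The code.** Fix a depth $H$ and let $k=B^H$. Place the message bits at the leaves of a complete $B$-ary tree, and let $s_v$ be the substring below node $v$. The codeword $\mathcal C(s)$ contains:

- a block $E(s_v)$ for every non-root node $v$;
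- for every edge, a PCP of proximity with $\alpha=\delta/3$ that the parent's block encodes some string and the child's block encodes the appropriate substring;
- enough copies of the root block $E(s)$ to make up at least a $1-\delta$ fraction of the codeword.

In each edge statement, the shorter block is virtually repeated so that each block forms at least a third of the verifier's input.

The length is $O(HBk\,\mathrm{polylog}\,k)$, which is at most $k^{1+2/H}$ for large $B$. The relative distance is at least $20\delta(1-\delta)>12\delta$.

Say that a block *represents* $t$ if it is within relative distance $\delta$ of $E(t)$. It represents at most one string. If an edge's input is $\alpha$-close to satisfying, its two blocks represent a string and the appropriate substring. Following a path down the tree gives:

> **(∗)** Fix any word, one root copy and a leaf $i$. Either some edge verifier on the path to $i$ rejects with probability at least $1/2$, or the root copy represents some $t$ and the leaf block represents $t_i$.

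**The decoder.** Read the constant-size block at leaf $i$. Output $\bot$ unless it equals $E(\beta)$ for a bit $\beta$. Then amplify the check that picks a random root copy and a random edge on the path and runs that edge's verifier. Output $\bot$ if a rejection is found, and $\beta$ otherwise.

Codewords are always decoded correctly. If the word is within relative distance $\delta/4$ of $\mathcal C(s)$, at least half the root copies represent $s$. If also $\beta\ne s_i$, then by (∗) the check rejects with probability at least $1/(4H)$.

So $O(\sqrt H)$ quantum queries suffice. Taking $H=\Theta(q^2)$ proves part 3.

**The testers.** Let $\Pi_i=\{\mathcal C(s):s_i=1\}$ and $\varepsilon=3\delta$. The tester for $\Pi_i$ performs three checks:

1. It checks that leaf block $i$ equals $E(1)$.
2. It runs the amplified path check using the first root copy.
3. It compares $O(1)$ random positions in random root copies with the first copy.

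It makes $O(\sqrt H)$ queries and always accepts $\Pi_i$.

Suppose it accepts a word with probability greater than $1/3$. By (∗), the first root copy represents some $t$ with $t_i=1$. By the third check, the root copies differ from the first in at most a $\delta$ fraction of positions on average. The word is therefore $3\delta$-close to $\mathcal C(t)\in\Pi_i$, so this is an $\varepsilon$-tester.

Codewords with $s_i=0$ are $2\varepsilon$-far from $\Pi_i$. By (8), some $\Pi_i$ requires $\Omega(k)=n^{1-O(1/q^2)}$ samples. This proves part 1.

**The proof of proximity.** Let
$$\Pi=\{(\mathcal C(s),\mathcal C(s')):s_i=s'_i=1\text{ for some }i\}.$$
The proof is the index $i$, and the verifier tests both halves for $\Pi_i$.

If $s$ and $s'$ have disjoint supports, their encoding is $2\varepsilon$-far from $\Pi$. As in [BBM, GuR], two parties holding $s$ and $s'$ can simulate a classical tester using shared randomness and one bit of communication per query. Set disjointness requires $\Omega(k)$ bits [KS], so the tester makes $\Omega(k)$ queries. This proves part 2. ∎

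## 6. Proof of Theorem 3

The property is a spectral one, in the spirit of [BHNZ]. Let $m=\lfloor n/200\rfloor$. Let $A$ be an $n\times2m$ standard Gaussian matrix with column space $\mathcal V$. Define
$$\mathrm{val}(x)=\max_{\psi\in\mathcal V,\ \|\psi\|=1}\ \sum_{i:x_i=1}\psi_i^2,\qquad \Pi_A=\{x:\mathrm{val}(x)\ge3/4\}.$$

**The quantum proof.** The verifier receives a state in $\mathbb C^n$. It measures the projector onto $\mathcal V$ and rejects on failure. It then measures an index $i$ and accepts if $x_i=1$. Its maximum acceptance probability is $\mathrm{val}(x)$.

Let $x$ be $\varepsilon$-far from $\Pi_A$, and suppose a unit vector $\psi\in\mathcal V$ has mass $\tau$ on the coordinates where $x_i=-1$. Flip the heaviest $\lfloor\varepsilon n\rfloor$ of those coordinates, or all of them if there are fewer. The remaining mass is at most $(1-\varepsilon/2)\tau$. It must exceed $1/4$, because the new string is not in $\Pi_A$.

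Hence $\mathrm{val}(x)\le3/4-\varepsilon/8$. Standard parallel repetition gives error $1/3$ with $O(\varepsilon^{-2})$ queries and $O(\varepsilon^{-2}\log n)$ qubits.

**Two input distributions.** In the *null* distribution, $x$ is uniform and independent of $A$.

For the *planted* distribution, write row $i$ of $A$ as $(a_i,b_i)\in\mathbb R^m\times\mathbb R^m$. Draw independent uniform $s,t\in\{\pm m^{-1/2}\}^m$, and put
$$g_i=\langle a_i,s\rangle,\qquad h_i=\langle b_i,t\rangle,\qquad x_i=\operatorname{sgn}(g_ih_i).$$

The vector $g+h$ lies in $\mathcal V$. We have $\mathbb E\,x_i(g_i+h_i)^2=4/\pi$ and $\mathbb E(g_i+h_i)^2=2$. By the law of large numbers, $\mathrm{val}(x)\ge\frac12+\frac1\pi-o(1)$ with probability $1-o(1)$. So planted inputs belong to $\Pi_A$ with probability $1-o(1)$.

Next fix $z$ with $|\sum_iz_i|\le0.1n$, and split the rows of $A$ into $A_+$ and $A_-$ according to $z$. Membership of $z$ in $\Pi_A$ requires a nonzero $v$ with $\|A_+v\|^2\ge3\|A_-v\|^2$.

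For $j\ge2m$, the singular values of a $j\times2m$ Gaussian matrix lie within $\sqrt{2m}+\lambda$ of $\sqrt j$, except with probability $2e^{-\lambda^2/2}$ [DS]. Thus, except with probability $e^{-\Omega(n)}$,
$$\|A_+v\|\le0.9\sqrt n\,\|v\|\quad\text{and}\quad\|A_-v\|\ge0.55\sqrt n\,\|v\|\quad\text{for all }v.$$
These inequalities exclude membership.

A null input satisfies $|\sum_ix_i|\le0.05n$ with probability $1-o(1)$. Take a union bound over the at most $2^{H_2(2\varepsilon)n}$ strings within distance $2\varepsilon n$ of it. For a sufficiently small absolute $\varepsilon$, null inputs are then $2\varepsilon$-far from $\Pi_A$ with probability $1-o(1)$.

**Samples do not distinguish the distributions.** Fix $R$ of size $j\le m/100$. The likelihood ratio of planted to null for $(A,x_R)$ is
$$\mathbb E_{s,t}\prod_{i\in R}\big(1+x_i\operatorname{sgn}(g_ih_i)\big).$$

Let $(s',t')$ be an independent copy of $(s,t)$, and put $\zeta=\langle s,s'\rangle$ and $\zeta'=\langle t,t'\rangle$. Standard Gaussians with correlation $\zeta$ have sign correlation $\frac2\pi\arcsin\zeta$, whose absolute value is at most $|\zeta|$. The second moment of the likelihood ratio under the null is therefore
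$$\mathbb E\left(1+\tfrac4{\pi^2}\arcsin\zeta\,\arcsin\zeta'\right)^j\le\mathbb E\,e^{j(\zeta^2+\zeta'^2)/2}\le(1-j/m)^{-1}.$$
For the last step, let $G$ be an independent standard Gaussian. Then
$$\mathbb E\,e^{j\zeta^2/2}=\mathbb E\,e^{\sqrt j\,G\zeta}\le\mathbb E\,e^{jG^2/(2m)}=(1-j/m)^{-1/2}.$$

The total variation distance is thus at most $\frac12\sqrt{1/99}<0.06$. At rate $p_0=10^{-5}$, we have $|R|\le m/100$ with probability $1-o(1)$.

If every $\Pi_A$ had a $2\varepsilon$-tester sampling at rate $p_0$, these testers would distinguish the two distributions with advantage $1/3-o(1)$. Hence some $\Pi_A$ has no such tester.

For that property, Theorem 1 shows that any classical-proof verifier must satisfy
$$C(\log n)^5\left(\frac{\ell}{\lfloor\varepsilon n\rfloor}\right)^{c/q^2}>p_0.$$
Rearranging gives $\ell\ge n/(\log n)^{O(q^2)}$. ∎
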